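\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\indent Theorem}
\newtheorem{lemma}{\indent Lemma}
\newtheorem{proposition}{\indent Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\fin}{\hfill\rule{6pt}{6pt}\medskip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\title{Characteristic cycles and the canonical and semicanonical bases of $U^+(\mathfrak{sl}_{n+1})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

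\begin{document}
\maketitle

\begin{abstract}
For every $n$, we determine the transition matrix between the canonical basis of $U^+(\mathfrak{sl}_{n+1})$, given by the indecomposable objects of its categorification in characteristic zero, and Lusztig's semicanonical basis. Up to explicit signs, its entries are the multiplicities in the characteristic cycles of the simple perverse sheaves. Equivalently, the semicanonical basis consists of the local Euler obstructions of the orbit closures. This proves a conjecture of Geiss, Leclerc and Schr\"oer in type $A$. We also prove, for the symmetric group, Lusztig's conjecture on constructible functions on the Steinberg variety.
\end{abstract}

\section{Introduction}

Khovanov and Lauda \cite{kl} and Rouquier \cite{rou} categorified the positive half of a quantum group by a monoidal category $\dot{\mathcal U}^+$, whose objects $\E_{i_1}^{(a_1)}\cdots\E_{i_l}^{(a_l)}$ lift the monomials in the divided powers. One would like to know its indecomposable objects, and how the monomials decompose. For $\mathfrak{sl}_3$, Sto\v si\'c \cite{st} answered both questions over the integers. The indecomposables are the shifts of $\E_1^{(a)}\E_2^{(b)}\E_1^{(c)}$ and $\E_2^{(a)}\E_1^{(b)}\E_2^{(c)}$ with $b\ge a+c$, and they lift Lusztig's canonical basis. In characteristic zero the indecomposables lift the canonical basis for every $\mathfrak{sl}_{n+1}$ \cite{vv}, but in general they are not monomials.

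Lusztig \cite{l00} constructed a second basis of $U^+(\mathfrak{sl}_{n+1})$, the semicanonical basis, in which every monomial has a direct expansion. The coefficients are Euler characteristics of varieties of flags in general modules over the preprojective algebra. The two bases agree exactly when $n\le4$ \cite{gls}. For $n=5$ they differ at the singularity where Kashiwara and Saito \cite{ksa} found a reducible characteristic cycle. The same singularity underlies Williamson's example \cite{wil}, which shows that in characteristic $2$ the indecomposables no longer lift the canonical basis. Geiss, Leclerc and Schr\"oer \cite[\S1.5]{gls} conjectured that the semicanonical elements which occur in a canonical one are those indexed by the components of its singular support.

In this paper we prove this conjecture for all $\mathfrak{sl}_{n+1}$, and we find the coefficients. The canonical basis $\{b_O\}$ and the semicanonical basis $\{f_O\}$ are indexed by the orbits $O$ of representations of the quiver $1\to\cdots\to n$. Let $m_{O,O'}$ be the multiplicity of the conormal variety of $O'$ in the characteristic cycle of the intersection complex of $\overline O$. Our main result (Theorem \ref{main}) is the formula
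\begin{equation}\label{intro}
b_O=\sum_{O'}(-1)^{\dim O-\dim O'}\,m_{O,O'}\,f_{O'}.
\end{equation}

We deduce it from a statement about bigraded modules over $\C[X,Y,Z]$, which are the critical points of $\tr(ZYX-ZXY)$. The Euler characteristic of the Milnor fibre of this function integrates to zero over the quotients of a module with a general presentation (Theorem \ref{van}). To prove this, we insert an invertible operator $g$ into one of the two monomials. Then the Euler characteristic vanishes at each critical point separately (Lemma \ref{local}). We come back to $g=1$ by Springer theory. What allows this is an estimate for a singular support (Lemma \ref{est}), and it is derived from the fact that $XYZ$ is central.

The closest earlier work is that of Deng and Xu \cite{dx}. They studied the conjecture in its form with multiplicities, reduced it in type $A$ to the vanishing of Euler characteristics of certain nearby cycles, and carried this out for $A_2$. Our Proposition \ref{red} is a reduction of the same kind. The description of stable flags as submodules, which we use to apply it, is a case of a construction from \cite{gls2}. Fang, Lan and Xiao \cite{flx} showed that the transition matrix is unitriangular. Hennecart \cite{hen} and Fang and Lan \cite{fl} used characteristic cycles to compare the canonical basis with the fundamental classes of Lagrangian components.

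The conjecture of \cite{gls} has an earlier counterpart for Weyl groups, due to Lusztig \cite{l97}. In Section \ref{sym} we prove it for the symmetric group (Theorem \ref{weyl}).

Our arguments are specific to type $A$, and we make no claim about the other types.

\section{$U^+(\mathfrak{sl}_{n+1})$ and its bases}

All varieties are complex, and $\int(\cdot)\,d\chi$ denotes integration with respect to the Euler characteristic. For a proper map $\pi$, the function $\pi_*1$ sends a point to the Euler characteristic of its fibre. By $U^+$ we denote the positive half of the enveloping algebra of $\mathfrak{sl}_{n+1}$, with generators $E_1,\dots,E_n$.

\subsection{Monomials and the canonical basis}

Let $V=V_1\oplus\cdots\oplus V_n$ be a graded vector space, and let $\mathbf E_V$ be the space of operators of degree $1$ on $V$. The group $\prod GL(V_a)$ has finitely many orbits on $\mathbf E_V$. The trace form identifies $\mathbf E_V^*$ with the operators of degree $-1$.

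Let $E_\ii=E_{i_1}^{(a_1)}\cdots E_{i_l}^{(a_l)}$ be a monomial of weight $\dim V$. A flag of type $\ii$ is a chain of graded subspaces $0=U^0\subset\cdots\subset U^l=V$, with $U^k/U^{k-1}$ of dimension $a_k$ and concentrated in degree $i_k$. The pairs $(x,U)$ such that $x\in\mathbf E_V$ preserves $U$ form a smooth irreducible variety, with a proper map $\pi_\ii$ to $\mathbf E_V$.

We identify the weight space of $U^+$ with the invariant functions on $\mathbf E_V$, so that $E_\ii=\pi_{\ii*}1$. Then the canonical basis at $q=1$ consists of the functions
\[
b_O=(-1)^{\dim O}\chi(IC_O),
\]
where $IC_O$ is the simple perverse sheaf of the orbit $O$, and $\chi$ is taken stalkwise \cite{l90,l91}.

\subsection{The semicanonical basis}

The conormal space at $x\in O$ consists of those $\xi\in\mathbf E_V^*$ that commute with $x$. Let $\Lambda_O$ be the closure of the conormal bundle of $O$. Let $\F_\ii(O)$ be the variety of flags of type $\ii$ preserved by both $x$ and $\xi$, for a general point $(x,\xi)\in\Lambda_O$. The semicanonical basis \cite{l00} is the unique basis $\{f_O\}$ such that, for all monomials,
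\begin{equation}\label{semi}
E_\ii=\sum_O\chi(\F_\ii(O))\,f_O.
\end{equation}

\subsection{Characteristic cycles}

The local Euler obstructions $\Eu_O$ of the varieties $\overline O$ form a third basis. Write $CC(IC_O)=\sum m_{O,O'}[\Lambda_{O'}]$. By Kashiwara's index theorem (see \cite[\S4.3]{dim}),
\begin{equation}\label{index}
b_O=\sum_{O'}(-1)^{\dim O-\dim O'}\,m_{O,O'}\Eu_{O'}.
\end{equation}

\section{Milnor fibres and graded modules}

\subsection{Some properties of Milnor fibres}

Let $\phi$ be a regular function on a smooth variety, and let $\phi(p)=0$. We denote by $e(\phi,p)$ the Euler characteristic of the Milnor fibre of $\phi$ at $p$. It is $1$ if $p$ is not critical, and $0$ if $\phi$ vanishes near $p$. The nearby cycles of the constant sheaf split into the generalized eigensheaves $\psi_{\phi,\zeta}$ of the monodromy, where $\zeta$ runs over roots of unity. After a common shift these are perverse. For $\zeta\ne1$ they are supported on the critical locus. Nearby cycles commute with smooth pullback and with proper direct image.

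We shall use the following known facts. See \cite{dim} for those without a reference.

\begin{enumerate}
\item[(M1)] At a critical point, the Lefschetz number of the monodromy of the Milnor fibre is zero \cite{ac}. Subtracting it from the Euler characteristic gives
\begin{equation}\label{ac}
e(\phi,p)=\sum_{\zeta\ne1}(1-\zeta)\,\chi(\psi_{\phi,\zeta})_p.
\end{equation}
\item[(M2)] Let $\C^*$ act and fix $p$. If $\phi$ is invariant, then $e(\phi,p)$ does not change when $\phi$ is restricted to the fixed locus. If $\phi$ has weight $1$ and $p$ is critical, then the monodromy is trivial, and so $e(\phi,p)=0$.
\item[(M3)] Adding to $\phi$ a form $\sum a_kb_k$ in new variables changes the stalks of $\psi_{\phi,\zeta}$, $\zeta\ne1$, only by an even shift (Thom--Sebastiani).
\item[(M4)] If the variety has dimension $m$, then $(-1)^m(1-e(\phi,\cdot))$ is the Behrend function of the critical scheme of $\phi$. Under a smooth morphism of relative dimension $r$, the Behrend function pulls back to $(-1)^r$ times the Behrend function \cite[\S1]{beh}.
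\item[(M5)] Given a smooth morphism to a variety, the restriction of $\phi$ to a general fibre has the same numbers $e$ as $\phi$, at all zeros of $\phi$ in that fibre. Indeed, a general fibre is transversal to a Thom stratification of $\phi^{-1}(0)$.
\end{enumerate}

\begin{lemma}\label{unip}
If $e(\phi,p)=0$ at all critical points $p\in\phi^{-1}(0)$, then $\psi_{\phi,\zeta}=0$ for all $\zeta\ne1$.
\end{lemma}

\textbf{Proof:} Otherwise, let $p$ be a general point of a component of the support of $\bigoplus_{\zeta\ne1}\psi_{\phi,\zeta}$. By perversity, the stalk at $p$ lies in a single degree. Since $\mathrm{Re}(1-\zeta)>0$, the sum (\ref{ac}) is nonzero. \fin

\subsection{Graded modules over $\C[X,Y,Z]$}

We grade $S=\C[X,Y,Z]$ by $\Z^2$, with
\[
\deg X=(1,0),\qquad \deg Y=(0,1),\qquad \deg Z=(-1,-1).
\]
Let $N=\bigoplus N_p$ be a finite-dimensional $\Z^2$-graded space, with dimension vector $d$ and total dimension $|d|$. On the space of triples of operators on $N$ of the above degrees, we have the function
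\[
\Omega=\tr(ZYX-ZXY).
\]
Its critical scheme is the scheme $\Rep_d$ of commuting triples, that is, of graded $S$-module structures on $N$. For such a module we write $e(N)$ for the value of $e(\Omega,\cdot)$.

For a finitely generated graded module $M$, let $\Quot_d(M)$ be the projective scheme of its graded quotients with dimension vector $d$. We set
\[
\Delta_d(M)=\int_{N\in\Quot_d(M)}e(N)\,d\chi.
\]
In algebraic families of modules this is a constructible function.

The operators $X,Y,Z$ are nilpotent on $N$, so monomials of length at least $|d|$ act as zero. Fix $L\ge|d|$. A \emph{presentation} is a degree zero map $\rho:P_1\to P_0$ of finitely generated free graded modules, taken modulo monomials of length greater than $L$. For given $P_0$ and $P_1$ the presentations form a finite-dimensional vector space, and $\Quot_d(\coker\rho)$ is well defined.

\subsection{The modules $F_z$}

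Let $W$ be a finite-dimensional $\Z^2$-graded space, and let $F=\C[X,Y]\otimes W$. We identify $F_p$ with the subspace $\bigoplus_{p'\le p}W_{p'}$ of $W$, where the order is componentwise. Then $X$ and $Y$ act by inclusions. Set
\[
\zz=\{z\in\mathrm{End}(W)\mid zF_p\subset F_{p-(1,1)}\text{ for all }p\}.
\]
Letting $Z$ act by $z\in\zz$ turns $F$ into an $S$-module $F_z$. We denote by $\mathcal Q_d\to\zz$ the family of the schemes $\Quot_d(F_z)$.

\begin{lemma}\label{smooth}
Let $\tilde{\mathcal Q}_d\to\mathcal Q_d$ be the principal bundle of graded isomorphisms between the quotient and $N$. Then $\tilde{\mathcal Q}_d\to\Rep_d$ is smooth, of constant relative dimension.
\end{lemma}

\textbf{Proof:} A point over a given module consists of a $\C[X,Y]$-linear surjection $\kappa:F\to N$ and an element $z\in\zz$, with $\kappa(zw)=Z\kappa(w)$ for $w$ in a homogeneous basis of $W$. The maps $\kappa$ form an open subset of the space of graded linear maps $W\to N$. Since $\kappa$ is onto, the conditions on $z$ are independent affine linear equations. \fin

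\section{Comparison of the two bases}

\begin{theorem}\label{main}
For every $n$ and every orbit $O$ we have $f_O=\Eu_O$. Consequently, formula (\ref{intro}) holds.
\end{theorem}

In particular, $f_{O'}$ occurs in $b_O$ exactly when $\Lambda_{O'}$ lies in the singular support of $IC_O$, and $b_O=f_O$ exactly when this singular support is irreducible. This is the conjecture as stated in \cite{gls}.

The theorem also describes the decomposition of an arbitrary monomial object of $\dot{\mathcal U}^+$ in characteristic zero. Let $n_O$ be the number of its indecomposable summands that lift $b_O$, up to shift. These numbers are the unique solution of the unitriangular system
\[
\sum_O(-1)^{\dim O-\dim O'}\,m_{O,O'}\,n_O=\chi(\F_\ii(O')).
\]

We obtain Theorem \ref{main} from the following vanishing theorem.

\begin{theorem}\label{van}
For any $d$, $P_0$ and $P_1$, and a general presentation $\rho:P_1\to P_0$, we have $\Delta_d(\coker\rho)=0$.
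\end{theorem}

Only the integral is claimed to vanish. For ungraded commuting triples, the analogue of $e(N)$ is known to take nonzero values \cite{jks}.

\subsection{Reduction to graded modules}

In this subsection we assume Theorem \ref{van}. Let an algebraic group act with finitely many orbits on $\mathbf E$, which is a vector space or a product of flag varieties. Let $\pi:\tilde\F\to\mathbf E$ be a proper equivariant map from a smooth irreducible variety. Fix an orbit $O$ and a point $x\in O$, with conormal space $\mathfrak c$. Let $\mathcal C$ be the scheme of pairs $(\xi,p)\in\mathfrak c\times\pi^{-1}(x)$ with $\xi\circ d\pi_p=0$, and let $\mathcal C_\xi$ be its fibre over $\xi$.

\begin{proposition}\label{red}
Suppose that, for some $W$ and $d$, there is a linear surjection $\zz\to\mathfrak c$ such that $\zz\times_{\mathfrak c}\mathcal C\cong\mathcal Q_d$ as schemes over $\zz$. Then the coefficient of $\Eu_O$ in $\pi_*1$ is $\chi(\mathcal C_\xi)$, for general $\xi$.
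\end{proposition}

\textbf{Proof:} Choose a transversal slice to $O$ at $x$, identified with a neighbourhood of $0$ in $\mathfrak c^*$. By equivariance, its preimage $\mathcal S\subset\tilde\F$ is smooth near $\pi^{-1}(x)$. On $\mathfrak c\times\mathcal S$ consider the function $\phi(\xi,p)=\langle\xi,\pi(p)\rangle$.

The coefficient of $\Eu_O$ in an invariant function is its value at $x$ minus its integral over the complex link of $O$ (see \cite[\S\S4.1, 4.3]{dim}). By properness and (M5), for $\pi_*1$ this equals
\begin{equation}\label{coef}
\int_{p\in\pi^{-1}(x)}\big(1-e(\phi,(\xi,p))\big)\,d\chi,
\end{equation}
with $\xi$ general.

The critical scheme of $\phi$ is $\mathcal C$. Indeed, the derivatives along $\mathfrak c$ cut out $\pi^{-1}(x)$. Along this fibre, $T\tilde\F$ is spanned by $T\mathcal S$ and the directions of the group action, and $\xi\circ d\pi$ kills the latter. So only $\mathcal C_\xi$ contributes to (\ref{coef}).

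By Lemma \ref{smooth}, the scheme $\tilde{\mathcal Q}_d$ is smooth over both $\mathcal C$ and $\Rep_d$, with constant relative dimensions. By (M4) there is a constant sign $\varepsilon$ such that
\[
1-e(\phi,(\xi,p))=\varepsilon\,(1-e(N))
\]
at corresponding points. At a point with $z=0$ we have $\xi=0$, and $Z=0$ on $N$. Rescaling $\xi$, respectively $Z$, and using (M2), we see that both numbers $e$ vanish there. Hence $\varepsilon=1$, and (\ref{coef}) equals $\chi(\mathcal C_\xi)-\Delta_d(F_z)$ for general $z$.

Finally, $F_z$ is the cokernel of $Z-z:P_1\to P_0$. Here $P_0=S\otimes W$, the module $P_1$ is its shift, and $z$ is viewed as a matrix over $\C[X,Y]$. Consider the map $(u,z)\mapsto(Z-z)u$ to the space of presentations, where $u$ is an automorphism of $P_1$ modulo monomials of length greater than $L$. Its differential at $(1,0)$ is $(\dot u,\dot z)\mapsto Z\dot u-\dot z$, which is onto. So the map is dominant, and Theorem \ref{van} gives $\Delta_d(F_z)=0$ for general $z$. \fin

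\textbf{Proof of Theorem \ref{main}:} We use the monomials whose sequence of indices is
\[
1;\quad 2,1;\quad 3,2,1;\quad\dots;\quad n,\dots,2,1,
\]
with arbitrary nonnegative exponents. A flag of such a type consists of subspaces $U_{a,b}\subset V_a$ of prescribed dimensions, increasing in $b$, with $U_{a,b}=0$ for $b<a$ and $U_{a,n}=V_a$. It is preserved by $x$, respectively by $\xi$, exactly when
\begin{equation}\label{stab}
xU_{a,b}\subset U_{a+1,b},\qquad\text{respectively}\qquad \xi U_{a,b}\subset U_{a-1,b-1}.
\end{equation}
The first condition implies $U_{a,b}\subset\ker(V_a\to V_{b+1})$.

These monomials span $U^+$. To see this, prescribe the dimensions of these kernels for a given orbit. Then $\pi_{\ii*}1$ equals $1$ on that orbit, and it vanishes on an orbit unless all its kernels are at least as large. By (\ref{semi}) and (\ref{index}), it is therefore enough to show that, for these monomials, the coefficient of $\Eu_O$ in $E_\ii$ is $\chi(\F_\ii(O))$.

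At a point $(x,U)$, the image of $d\pi_\ii$ is the sum of $T_xO$ and the space of elements of $\mathbf E_V$ that preserve $U$. The annihilator of the latter consists of the $\xi$ that preserve $U$. Thus $\mathcal C$ is defined by (\ref{stab}), and its general fibre is $\F_\ii(O)$. This argument and the next one apply to points with values in any $\C$-algebra.

Decompose $(V,x)$ into interval modules $[a,b]$, $1\le a\le b\le n$, and let $W_{(a,b)}$ be the multiplicity space of $[a,b]$. Then
\[
V_a=F_{(a,n)}/F_{(a,a-1)},\qquad \ker(V_a\to V_{b+1})=F_{(a,b)}/F_{(a,a-1)}.
\]
Each $z\in\zz$ induces an operator $\xi$ of degree $-1$ that commutes with $x$. Every such $\xi$ arises in this way. Indeed, its component from $[a,b]$ to $[a',b']$ is a multiple of the obvious map, and it vanishes unless $a'<a\le b'+1\le b$.

For $1\le a\le b\le n$, let $d_{(a,b)}$ be the prescribed codimension of $U_{a,b}$ in the kernel above, and put $d_p=0$ for all other $p$. If one of these numbers is negative, then $\pi_\ii^{-1}(x)$ is empty and both sides vanish. Otherwise, replace $U_{a,b}$ by its preimage in $F_{(a,b)}$, and take the whole of $F_p$ in the remaining degrees. Then (\ref{stab}), together with the inclusions $U_{a,b}\subset U_{a,b+1}$, says that these spaces form a submodule of $F_z$. So $\zz\times_{\mathfrak c}\mathcal C\cong\mathcal Q_d$, and Proposition \ref{red} applies. \fin

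The remainder of this section is devoted to Theorem \ref{van}.

\subsection{Proof of Theorem \ref{van}}

Let $G=\prod GL(N_p)$. Fix a homogeneous basis of $N$. Let $B\subset G$ be the subgroup of upper triangular matrices, and let $\tau=(\tau_1,\dots,\tau_{|d|})$ be the diagonal entries. For $g\in G$ and arbitrary operators $X,Y,Z$ of the given degrees, set
\[
\tilde\Omega=\tr(ZYXg-ZXY).
\]
The first of our two key lemmas is local.

\begin{lemma}\label{local}
Regard $\tilde\Omega$ as a function of $X,Y,Z$ and $g\in G$. Then $e(\tilde\Omega,p)=0$ at every critical point $p$.
\end{lemma}

We now add a presentation. Let the generators of $P_0$ and $P_1$ have degrees $p_r$ and $p'_s$, respectively. Set
\[
\rho_{sr}=\sum_v\theta_{s,r,v}\,v,
\]
where $v$ runs over the words in the noncommuting letters $X,Y,Z,g$ of length at most $L$ and of degree $p'_s-p_r$. Let $\Theta$ be the affine space of the coefficients $\theta$. Putting $g=1$ and letting the letters commute maps $\Theta$ onto the space of presentations.

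Let $\Y$ be the variety of tuples $(X,Y,Z,g,i,j,\theta)$, with $i_r\in N_{p_r}$ and $j_s\in N_{p'_s}^*$, such that the vectors $i_r$ generate $N$ under $X,Y,Z,g$. The group $G$ acts freely on $\Y$. Let $\Y_B$ and $\Y_1$ be the smooth subvarieties given by $g\in B$ and $g=1$. We define the invariant function
\[
\Phi=\tilde\Omega+j\rho i,\qquad\text{where } j\rho i=\sum_{s,r}j_s\rho_{sr}i_r.
\]
Since the $i_r$ generate $N$, the linear map $\theta\mapsto\rho i\in\bigoplus_sN_{p'_s}$ is onto. So the components of $j$ and of $\rho i$ are local coordinates, independent of $X,Y,Z,g$. By (M3), for $\zeta\ne1$ the stalks of $\psi_{\Phi,\zeta}$ on $\Y$ are those of $\psi_{\tilde\Omega,\zeta}$ along $\{j=0,\ \rho i=0\}$, up to an even shift, and they vanish elsewhere. The same holds on $\Y_1$, with $\Omega$ in place of $\tilde\Omega$.

Let $w=(w_1,\dots,w_l)$ generate the polynomial $G$-invariants of $(X,Y,Z,g,i,j)$, and let $w$ vanish at $(0,0,0,1,0,0)$. The map
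\[
\Pi=(\Phi,\tau,w,\theta):\ \Y_B/B\longrightarrow\C\times(\C^*)^{|d|}\times\C^l\times\Theta
\]
is proper. Indeed, the moduli space of framed representations generated by the framing is projective over the affine quotient \cite{king}, and a point of $\Y_B/B$ carries in addition only a $g$-stable flag in each $N_p$. The second key lemma controls the singularities of $\Pi$.

\begin{lemma}\label{est}
For general $\theta^0\in\Theta$ there are a neighbourhood of $o=(0,1,0,\theta^0)$ and a constant $\epsilon>0$ with the following property. If
\begin{equation}\label{cov}
\alpha\,d\Phi+\beta\cdot d\tau+\gamma\cdot d(w,\theta)=0
\end{equation}
at a point of $\Y_B$ that lies over this neighbourhood, then $|\gamma|\ge\epsilon|\beta|$.
\end{lemma}

We first show that the two lemmas imply the theorem. Fix $\zeta\ne1$, and work in the neighbourhood of $o$ given by Lemma \ref{est}. Let $\K=R\Pi_*\C$. Let $t$ be the first coordinate on the target, and let $\iota$ be the inclusion of $\{t\ne0\}$. Let $\K'$ be the tensor product of $\iota^*\K$ with the rank one local system of monodromy $\zeta^{-1}$ around $t=0$. Finally, let $\mathcal G$ be the cone of $\iota_!\K'\to R\iota_*\K'$. It is supported on $t=0$. Its stalk at a point vanishes exactly when $\zeta$ is not an eigenvalue of the monodromy on the nearby cycles of $\K$ at that point.

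Since $\Pi$ is proper, every covector $(\alpha,\beta,\gamma)$ in the singular support of $\K$ satisfies (\ref{cov}) at some point \cite[Proposition 5.4.4]{ks}. Hence it satisfies
\begin{equation}\label{ineq}
|\gamma|\ge\epsilon|\beta|.
\end{equation}
The singular supports of $\iota_!\K'$ and $R\iota_*\K'$ consist of limits of covectors from the singular support of $\K'$, modified by multiples of $dt$ \cite[Proposition 6.3.2]{ks}. So (\ref{ineq}) holds for these two complexes, and for $\mathcal G$.

Where the $\tau_k$ are distinct, the action map $G\times\Y_B\to\Y$ is smooth. Over this locus $\psi_{\Phi,\zeta}=0$ on $\Y_B/B$, by Lemmas \ref{local} and \ref{unip}, and so $\mathcal G=0$ there. Suppose that $\mathcal G\ne0$. Near a general point of its support, $\mathcal G$ is then supported on a hyperplane $\tau_k=\tau_{k'}$. So $d\tau_k-d\tau_{k'}$ lies in its singular support, which contradicts (\ref{ineq}). Thus $\mathcal G=0$.

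By (\ref{ineq}), the subvariety $\tau=1$ is non-characteristic for $R\iota_*\K'$. So the ordinary and the exceptional restrictions to it agree up to shift \cite[Proposition 5.4.13]{ks}, and the exceptional restriction commutes with $R\iota_*$. Therefore $\zeta$ is not an eigenvalue on the nearby cycles of $\K|_{\tau=1}$ at $o$.

The complex $\K|_{\tau=1}$ is the direct image from the locus in $\Y_B/B$ where $g$ is unipotent. The map from this locus to $\Y/G$ is obtained by smooth base change from the Springer resolution. The Springer sheaf contains a shift of the skyscraper sheaf at $1\in G$ as an equivariant direct summand \cite{bm}. So $\K|_{\tau=1}$ contains a shift of the direct image of the constant sheaf on $\Y_1/G$. We conclude that the sheaf $\psi_{\Phi,\zeta}$ on $\Y_1/G$ has no cohomology on the fibre over $o$.

The critical points of $\Phi|_{\Y_1}$ are given by $j=0$, $\rho i=0$ and the commutation of $X,Y,Z$. They satisfy $w=0$, since $X,Y,Z$ are then commuting nilpotent operators. Hence the critical points in the fibre over $o$ form $\Quot_d(\coker\rho)$, and
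\[
\int_{N\in\Quot_d(\coker\rho)}\chi(\psi_{\Omega,\zeta})_N\,d\chi=0.
\]
Multiplying by $1-\zeta$, summing over $\zeta$ and using (\ref{ac}), we obtain Theorem \ref{van}. \fin

\subsection{Proof of Lemma \ref{local}}

We shall decompose a critical point into closed curves, and then simplify the curves by passing to infinite cyclic covers. The decomposition rests on the next lemma. It is a form of the classical reduction of Gelfand--Ponomarev and Nazarova--Roiter, which was used for curves on surfaces in \cite{hkk}.

\begin{lemma}\label{blocks}
Consider finitely many finite-dimensional vector spaces, each with two filtrations. Suppose that the nonzero graded pieces of all these filtrations are matched in pairs by isomorphisms, and that matched pieces come from different spaces. Then each space is a direct sum of subspaces, called blocks, such that all terms of the filtrations are sums of blocks, and the isomorphisms take blocks onto blocks.
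\end{lemma}

\textbf{Proof:} We use descending induction on the number of pieces. Each space $H$ has a splitting $H=\bigoplus H_{ab}$ of its two filtrations. If every piece contains only one nonzero $H_{ab}$, these are the blocks.

Otherwise some piece, say $P=\bigoplus_bH_{ab}$, inherits a nontrivial filtration from the other filtration of $H$. Transport it to the partner $P'$ of $P$, and refine accordingly the two filtrations from which $P$ and $P'$ come. The new pieces are again matched, so by induction we have blocks for the refined data.

These blocks give two decompositions of $P$, one from $H$ and one from $P'$. Both split the filtration of $P$, and they agree on its graded pieces. So an automorphism $u$ of $P$, trivial on the associated graded space, takes the first to the second. Extend $u$ to $H$ by the identity on all $H_{a'b}$ with $a'\ne a$. Then $u$ preserves both original filtrations of $H$, and acts trivially on all their pieces except $P$. It remains to apply $u$ to the blocks of $H$. \fin

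\textbf{Step 1: systems.} Let $\Gamma$ be a trivalent graph with black and white nodes, whose edges join nodes of different colours. A \emph{system} on $\Gamma$ consists of the following data, of finite total dimension.
\begin{itemize}
\item For each node $T$, a $\Z/3$-graded space $R_T$ with an operator $x_T$ of degree $1$. The three components $x_{T,e}$ of $x_T$ are labelled by the edges $e$ at $T$.
\item For each edge $e$, two spaces $K_e$ and $C_e$, identified with the kernel and the cokernel of $x_{T,e}$ at both ends $T$ of $e$.
\end{itemize}
Choose retractions $r_{T,e}$ onto the kernels and sections $s_{T,e}$ of the cokernels. We define
\[
\Omega_\Gamma(y,h)=\sum_T\pm\tr\prod_{e\text{ at }T}h_{T,e}\,(x_{T,e}+s_{T,e}\,y_e\,r_{T,e}),
\]
where $y_e\in\Hom(K_e,C_e)$, and $h_{T,e}$ is an automorphism of the target of $x_{T,e}$. The sign is given by the colour, and the product is taken in cyclic order. We consider the germ of $\Omega_\Gamma$ at $y=0$, $h=1$.

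Up to isomorphism, this germ does not depend on the choices. Indeed, any other section has the form $s'=s+xa$ with $ra=0$, and
\[
x+s'yr=(x+syr)(1+ayr).
\]
The last factor is absorbed by the neighbouring $h$. A change of retraction is treated in the same way.

\medskip
\textbf{Step 2: reduction to a system.} The components of $X,Y,Z$ are the arrows of a triangulation of the plane with vertex set $\Z^2$. The two terms of $\tilde\Omega$ are sums over the black and the white triangles. Let $\Gamma$ be the dual graph.

At each vertex $p$ there are six corners of triangles, and $g_p$ is inserted in one of them. Let us instead insert independent elements of $GL(N_p)$ in all six. We may compose each of the six arrows at $p$ with its own automorphism of $N_p$, and in this way make five of the six insertions trivial. So the new function is a smooth pullback of $\tilde\Omega$.

Fix a point. Its arrows and insertions make each triangle $T$ into a space $R_T$ with an operator $x_T$, and so they define a system. For each arrow $x$, the map $(a,y,b)\mapsto a(x+syr)b$, with $a$ and $b$ invertible, is a submersion onto a neighbourhood of $x$. The factors $a$ and $b$ are absorbed by the insertions. Thus our germ and the germ of $\Omega_\Gamma$ have a common smooth pullback.

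It suffices to prove the following claim: \emph{for any system such that the base point is critical for $\Omega_\Gamma$, the number $e$ at the base point is zero.}

\medskip
\textbf{Step 3: strings and cycles.} The derivatives in $h$ give $x_T^3=0$. The derivative in $y_e$ says that the map $C_e\to K_e$ induced by $x_T^2$ is the same for the two ends of $e$.

Filter $\ker x_T$ by the subspaces $\ker x_T\cap\im x_T^{m-1}$, and $\coker x_T$ by the images of $\ker x_T^m$, for $m=1,2,3$. Then $x_T^{m-1}$ identifies the $m$-th graded pieces of the cokernel and of the kernel. In this way each $K_e$ and each $C_e$ receives two filtrations, and we apply Lemma \ref{blocks}.

Let $C'\subset\coker x_T$ and $K'\subset\ker x_T$ be matched blocks in the $m$-th pieces. Lift $C'$ to $\ker x_T^m$. After correcting the lift by elements of $\im x_T$, we obtain a subspace $R'$ with $x_T^{m-1}R'=K'$. We call $R'\oplus\cdots\oplus x_T^{m-1}R'$ a \emph{string} of length $m$. The strings generate $R_T$ and their kernels are independent, so $R_T$ is their direct sum. We choose $r$ and $s$ compatibly with this decomposition.

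Each string has one kernel block and one cokernel block. Each block belongs to one black and one white string. So the strings form cycles. Each cycle gives a closed walk in $\Gamma$, which goes from black to white along kernel blocks, and from white to black along cokernel blocks.

The walk turns back along the same edge exactly at the strings of length $3$. By the condition coming from $y_e$, such a string shares both its blocks with one string of the other colour, also of length $3$. We call the resulting cycle \emph{short}. The walks of all other cycles never turn back.

\medskip
\textbf{Step 4: covers.} A \emph{weighting} assigns integers to the strings and integers $\omega(e)$ to the edges. We require that, whenever two strings share a block at $e$, the weight of the white one minus that of the black one is $\omega(e)$.

A weighting defines actions of $\C^*$ on the spaces $R_T$. The two induced actions on $K_e\oplus C_e$ differ by a scalar, so they give the same action on $y_e$. Hence $\C^*$ acts on the variables $(y,h)$, fixes the base point and preserves $\Omega_\Gamma$. The restriction to the fixed locus is the function of a system on the $\Z$-cover of $\Gamma$ defined by $\omega$, formed by the weight spaces. Its base point is again critical, and by (M2) it has the same number $e$.

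Unless the weight is constant on each $R_T$, this operation increases the number of nonzero spaces $R_T$. That number is bounded by the total dimension. So we may assume that every weighting is constant on each $R_T$.

Giving weight $1$ to one cycle and weight $0$ to the others, we see that different cycles pass through disjoint subgraphs of $\Gamma$. Let $I$ be the subgraph of one cycle. Any integral $1$-cochain on $I$ whose sum along the walk is zero extends to a weighting, and therefore is exact. Thus $b_1(I)\le1$.

If the cycle is not short, then $I$ has no leaves. So $I$ is a circle, and the walk goes around it in one direction. For each edge of $I$, one of $K_e$ and $C_e$ is then zero. At each node of $I$ all strings occupy the same one or two components of $R_T$, so the remaining component is zero. Such a cycle contributes nothing to $\Omega_\Gamma$.

A short cycle contributes $\tr\,y_e(A-A')$, where the isomorphisms $A,A':C_e\to K_e$ depend submersively on $h$. Altogether, $\Omega_\Gamma=\sum a_kb_k$ in suitable coordinates. Its Milnor fibre is empty or homotopy equivalent to a sphere of odd dimension, and so $e=0$. \fin

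\subsection{Proof of Lemma \ref{est}}

\textbf{Step 1: a formal arc.} For each index $m$, consider the variety of solutions of (\ref{cov}) with $\beta_m=1$, and the closure of its image under $(\tau,w,\gamma,\theta)$. It suffices to show that this closure does not contain $\{(1,0,0)\}\times\Theta$.

Suppose that it does. Then there is a solution over the fraction field $K$ of a complete discrete valuation ring $(\OO,\mm)$, whose image specializes to the generic point of $\{(1,0,0)\}\times\Theta$. Thus $\tau-1$, $w$ and $\gamma$ have entries in $\mm$, and $\OO=k[[\varpi]]$ for a field $k$ containing $\C(\theta)$. We write $\equiv$ for congruence modulo $\mm$. We shall use the derivation $D_0=\varpi\,\partial/\partial\varpi$, and the derivations $\partial/\partial\theta_{s,r,v}$, extended to $k$ and then coefficientwise to $K$. All of them preserve every power of $\mm$.

Let $\sigma\in\OO$ be nonzero, and put $\lambda=\sigma\alpha$. We call \emph{special letters} the covectors $J_s=\lambda j_s$ and the seven operators $\lambda c'$, where $c'$ is a cyclic rotation of one of the words $ZYXg$ and $ZXY$. Consider the traces of closed paths in $X,Y,Z,g,i,j$ and the special letters. By \cite{lp}, they are polynomials in finitely many such traces, homogeneous with respect to the number of special letters. Those without special letters lie in $\OO$. So, after adjoining a root of $\varpi$, we can choose $\sigma$ so that all traces lie in $\OO$, and
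\begin{equation}\label{alt}
\sigma=1,\quad\text{or some trace containing a special letter is a unit.}
\end{equation}

Finitely many matrices, all of whose words have integral traces, preserve a lattice. (On each composition factor this follows from the nondegeneracy of the trace form, and the remaining blocks can be rescaled.) We apply this to $N\oplus\C$, with the projections onto the graded components included among the matrices. Since $G(K)=G(\OO)B(K)$, we can act by an element of $B(K)$ so that all our letters, including the special ones, have entries in $\OO$. Then $g^{-1}$ does too.

We shall prove the following:
\begin{equation}\label{goal}
\text{every trace containing a special letter lies in }\mm.
\end{equation}

\medskip
\textbf{Step 2: the equations.} For a letter $A$, define the cyclic derivative by $d\phi=\sum_A\tr(dA\,\partial_A\phi)$. Then
\[
\partial_X\tilde\Omega=gZY-YZ,\qquad \partial_Y\tilde\Omega=XgZ-ZX,\qquad \partial_Z\tilde\Omega=YXg-XY.
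\]
For $A\in\{X,Y,Z,g\}$ set
\[
R_A=\partial_A(J\rho i)=\sum_{s,r,v}\theta_{s,r,v}\sum_{v=v'Av''}v''i_rJ_sv'.
\]
Multiply (\ref{cov}) by $\sigma$. Since $\gamma\equiv0$, we obtain
\begin{equation}\label{eqs}
\lambda\,\partial_A\tilde\Omega\equiv-R_A\quad(A=X,Y,Z),\qquad J\rho\equiv0,\qquad \lambda\rho i\equiv0.
\end{equation}
The derivatives along the entries of $g$ above the diagonal show that
\[
H=(\lambda ZYX+R_g)\,g
\]
is upper triangular modulo $\mm$. The derivative along $\tau_m$ gives $H_{mm}\equiv-\sigma$.

This already shows that (\ref{goal}) leads to a contradiction. By (\ref{alt}) it gives $\sigma=1$. It also gives $\tr H^a\equiv0$ for all $a\ge1$, so that $H$ is nilpotent modulo $\mm$. But $H_{mm}\equiv-1$.

If $\lambda\in\OO$, then (\ref{goal}) follows from $w\equiv0$. So we assume that $\lambda$ has valuation $-\nu<0$. Then $j\equiv0$ and $\rho i\equiv0$.

Let $C=\lambda ZXY$. Let $\mathcal J$ be the $\OO$-span of the operators $v''i_rJ_sv'$, where $v'$ and $v''$ are words in $X,Y,Z,g$. In the sequence
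\[
ZYXg,\quad ZXY,\quad XgZY,\quad XYZ,\quad YXgZ,\quad YZX,\quad gZYX
\]
any two consecutive terms differ by $\pm A\,\partial_A\tilde\Omega$ or $\pm(\partial_A\tilde\Omega)A$, for some $A\in\{X,Y,Z\}$. By (\ref{eqs}), all seven special operators therefore lie in $C+\mathcal J$ modulo $\mm$. Each of $X,Y,Z,g$ intertwines two of the rotations. Hence its commutator with $C$ lies in $\mathcal J$ modulo $\mm$.

\medskip
\textbf{Step 3: the induction.} We prove, by induction on $q\ge0$, the statement
\begin{equation}\label{hyp}
J_s\,v\,i_r\equiv0\quad\text{for all words $v$ in $X,Y,Z,g,C$ with fewer than $q$ letters $C$.}
\end{equation}
It is empty for $q=0$. Let $q\ge1$, and assume it for $q-1$.

Consider a vector $vi_r$ or a covector $J_sv$, where $v$ contains at most $q-1$ special operators. Modulo $\mm$, we may replace these operators by $C$, and move them past the other letters. Indeed, by Step 2 each error term contains a scalar factor $J_{s'}v'i_{r'}$ with at most $q-2$ special operators, and such factors vanish. We call this \emph{sliding}. In particular,
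\begin{equation}\label{rel}
\rho\,C^bi\equiv0,\qquad JC^a\rho\equiv0,\qquad\text{for } a,b\le q-1.
\end{equation}

Now set
\[
\Omega_q=\tfrac1q\tr\big((ZYXg)^q-(ZXY)^q\big),
\]
so that $\lambda^q\Omega_q\in\OO$. Let $D$ be one of our derivations. We compute $\lambda^qD\Omega_q$ modulo $\mm$. Write $D\rho=D_\theta\rho+\sum_AD_A\rho$, according to whether $D$ falls on a coefficient or on a letter $A\in\{X,Y,Z,g\}$. All the sums below are over $a+b=q-1$.

For $A\in\{X,Y,Z\}$, write $\partial_A\tilde\Omega=P-Q$ as in Step 2. The terms of $D\Omega_q$ containing $DA$ add up to
\[
\tr\Big(DA\,\big(P(AP)^{q-1}-Q(AQ)^{q-1}\big)\Big)=\sum\tr\Big(DA\,(PA)^b(P-Q)(AQ)^a\Big).
\]
Here $\lambda PA$ and $\lambda AQ$ are special operators. By (\ref{eqs}) and sliding, the contribution to $\lambda^qD\Omega_q$ is congruent to
\[
-\sum\tr(DA\,C^bR_AC^a)\equiv-\sum JC^a(D_A\rho)C^bi.
\]

The terms containing $Dg$ contribute $\tr\big((\lambda ZYXg)^qg^{-1}Dg\big)$. In the expansion of $H^q$, the terms with at least two factors $R_g$ vanish modulo $\mm$, by the induction hypothesis. Sliding in the other terms gives
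\[
\tr\big((\lambda ZYXg)^qg^{-1}Dg\big)\equiv\tr(H^qg^{-1}Dg)-\sum JC^a(D_g\rho)C^bi.
\]
Modulo $\mm$, the matrix $H$ is upper triangular, and $g^{-1}Dg$ is strictly upper triangular because $\tau\equiv1$. So the first term on the right vanishes.

Adding the four contributions, we get
\[
\lambda^qD\Omega_q\equiv\sum JC^a(D_\theta\rho-D\rho)C^bi.
\]
On the other hand, by (\ref{rel}) and $D\mm\subset\mm$,
\[
JC^a(D\rho)C^bi=JC^a\,D(\rho C^bi)-JC^a\rho\,D(C^bi)\equiv0.
\]
After one more sliding we arrive at the key identity
\begin{equation}\label{key}
\lambda^qD\Omega_q\equiv q\sum_{s,r,v}(D\theta_{s,r,v})\,J_s\,v\,C^{q-1}i_r.
\end{equation}

Take first $D=D_0$. The right hand side is zero, and the left hand side is congruent to $\nu q\,\lambda^q\Omega_q$. Hence $\Omega_q\in\mm^{\nu q+1}$. But then the left hand side of (\ref{key}) lies in $\mm$ for all our derivations. Taking $D=\partial/\partial\theta_{s,r,v}$, we obtain $J_svC^{q-1}i_r\equiv0$ for all words $v$ in $X,Y,Z,g$ of length at most $L$. (For words of the wrong degree this is trivial.) Since $L\ge|d|$, these words span the subspace generated modulo $\mm$ by any given vector. So the congruence holds for words of any length, and sliding gives (\ref{hyp}) for $q$.

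\medskip
\textbf{Step 4: nilpotence.} Reduce everything modulo $\mm$. Let $N'$ be the graded subspace generated by the $i_r$ under $X,Y,Z,g,C$. By (\ref{hyp}), all $J_s$ vanish on $N'$. So $\mathcal J$ maps $N$ into $N'$ and kills $N'$. It follows that on $N'\oplus N/N'$ the seven special operators coincide with $C$ and commute with $X,Y,Z,g$.

Over $K$, the operator $\lambda ZXY$ on $N_p$ and the operator $\lambda YZX$ on $N_{p+(0,1)}$ have the same traces of positive powers. Therefore
\[
\tr(C^a|_{N_p})\equiv\tr(C^a|_{N_{p+(0,1)}}),\qquad a\ge1.
\]
Since $N$ has finite support, all these traces vanish, and $C$ is nilpotent. Being central on $N'\oplus N/N'$, it makes the trace of every word in $X,Y,Z,g$ containing a special operator vanish. The closed paths through $i$ vanish because $J$ and $j$ kill $N'$. This proves (\ref{goal}), and with it the lemma. \fin

\section{Lusztig's conjecture for the symmetric group}\label{sym}

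The Steinberg variety of $GL_n$ consists of the triples $(z,A,B)$, where $A$ and $B$ are complete flags in $\C^n$, and $z$ is an operator with $zA_a\subset A_{a-1}$ and $zB_b\subset B_{b-1}$. Its components $\Lambda_w$, $w\in S_n$, are the closures of the conormal bundles of the orbits $O_w$ of pairs of flags. For a simple reflection $s_k$, the component $\Lambda_{s_k}$ is given by $A_a=B_a$ for $a\ne k$, and $zA_{k+1}\subset A_{k-1}$.

Lusztig \cite{l97} showed that the characteristic functions of the $\Lambda_{s_k}$ generate a copy of $\Z[S_n]$ under the convolution
\[
(f*f')(z,A,B)=\int_{A'}f(z,A,A')\,f'(z,A',B)\,d\chi.
\]
This algebra has a basis $\{f_w\}$, where $f_w$ has general value $1$ on $\Lambda_w$, and $0$ on the other components. He conjectured that this basis agrees, up to the sign conventions, with the one given by the classes $[\Lambda_w]$ in top homology. Under the characteristic cycle map, $[\Lambda_w]$ corresponds up to sign to the Euler obstruction of $\overline O_w$. So the conjecture is the following statement.

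\begin{theorem}\label{weyl}
For every $w\in S_n$, the restriction of $f_w$ to $z=0$ is $\Eu_{O_w}$. Consequently, formula (\ref{intro}) holds for the Kazhdan--Lusztig basis of $\Z[S_n]$ and the characteristic cycles of Schubert varieties.
\end{theorem}

\textbf{Proof:} Fix $w$, and let $r(a,b)$ be the value of $\dim(A_a\cap B_b)$ on $O_w$. Let $\tilde\F$ be the variety of arrays of subspaces $U_{a,b}\subset\C^n$, $0\le a,b\le n$, increasing in both indices, with $\dim U_{a,b}=r(a,b)$. Let $\pi$ send an array to the flags $A_a=U_{a,n}$ and $B_b=U_{n,b}$.

Each monotone lattice path from $(0,0)$ to $(n,n)$ gives a complete flag. Move the path from one boundary of the array to the other, one unit square at a time. Crossing a square changes the flag only when $r(a,b)-r(a-1,b-1)=2$, and then it changes one subspace arbitrarily. So $\tilde\F$ is a Bott--Samelson variety of galleries.

Let $h_w$ be the corresponding product of generators. Its value at $(z,A,B)$ is the Euler characteristic of the variety of arrays over $(A,B)$ that satisfy
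\begin{equation}\label{arr}
zU_{a,b}\subset U_{a-1,b-1}\quad\text{for all }a,b.
\end{equation}
Indeed, for the squares that change the flag this is the definition of $\Lambda_{s_k}$. For the other squares it holds because $z$ lowers every flag of the gallery.

Since $U_{a,b}\subset A_a\cap B_b$, the function $h_w$ is supported over $\overline O_w$, and it equals $1$ over $O_w$. So the $h_w$ form a basis of Lusztig's algebra. Moreover, $h_w|_{z=0}=\pi_*1$. It is therefore enough to show that the coefficient of $\Eu_{O_y}$ in $\pi_*1$ is the general value of $h_w$ on $\Lambda_y$.

Fix $(A,B)\in O_y$. A common splitting of the two flags makes $\C^n$ into a graded space $W$ with $F_{(a,b)}=A_a\cap B_b$, and the conormal space at $(A,B)$ is $\zz$. The image of $d\pi$ is spanned by $T O_y$ and by the parabolic subalgebras attached to the steps of the gallery, acting on the last flag. An element $z\in\zz$ annihilates these subalgebras exactly when (\ref{arr}) holds, and this is true over any $\C$-algebra.

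Thus $\mathcal C=\mathcal Q_d$, where $d_{(a,b)}=\dim F_{(a,b)}-r(a,b)$ inside the array and $d_p=0$ outside it. (If one of these numbers is negative, the fibre is empty and both sides vanish.) The theorem now follows from Proposition \ref{red}. \fin

\end{document}
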